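\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prob}[thm]{Problem}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\def\A{{\mathbb A}}
\def\bR{{\mathbb R}}
\def\cO{{\mathcal O}}
\def\cT{{\mathcal T}}
\def\fm{{\mathfrak m}}
\def\fn{{\mathfrak n}}
\def\fc{{\mathfrak c}}
\def\fp{{\mathfrak p}}
\def\Spec{\operatorname{Spec}}
\def\GL{\operatorname{GL}}
\def\SL{\operatorname{SL}}
\def\diag{\operatorname{diag}}
\def\id{{\mathrm{id}}}

\begin{document}

\title[Stable rectification of affine spaces]
{Stable rectification of affine spaces\\ in codimension at least four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
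The Embedding Problem asks whether a closed embedding $f:\A^d\to\A^n$ can be
made linear by a polynomial automorphism of $\A^n$. Its stable form asks the
same for $f\times\id_{\A^l}$, which has the same codimension. We prove the
stable form over every field of characteristic zero, for all $d$, as soon as
$n-d\geq 4$. The main step needs no stabilization: up to tame automorphisms,
every such embedding preserves one coordinate. As an application, every affine
space embedded in codimension at least four is an ideal-theoretic complete
intersection.
\end{abstract}

\maketitle

\noindent{\small 2020 Mathematics Subject Classification: 14R10, 14R25, 14M10\\
Keywords: Embedding Problem, polynomial automorphisms, complete intersections}

\tableofcontents

\section*{Introduction}

Let $C$ be a ring. By an \emph{embedding} we mean a closed immersion
$f:\A^d_C\to\A^n_C$ over $C$. We write $c=n-d$ for its codimension and
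$I\subset C[y_1,\dots,y_n]$ for the ideal of its image. The embedding is
\emph{rectifiable} if there is a $C$-automorphism $\alpha$ of $\A^n_C$ with
$$
\alpha f(x_1,\dots,x_d)=(x_1,\dots,x_d,0,\dots,0).
$$
Equivalently, $I$ is generated by a \emph{partial coordinate system}, that is,
by $c$ members of a system of $n$ generators of the $C$-algebra
$C[y_1,\dots,y_n]$. We call $f$ \emph{stably rectifiable} if
$$
f\times\id\;:\;\A^{d+l}_C\to\A^{n+l}_C
$$
is rectifiable for some $l\geq0$. This operation preserves the codimension. It
is different from composing $f$ with an inclusion $\A^n\subset\A^{n+l}$, which
makes every embedding rectifiable once $l\geq d$.
\medbreak

The first of the following two questions is one of the basic problems on affine
space (see \cite{Kr}). The second is its stable form.

\begin{prob}\label{problem}
Let $k$ be a field of characteristic zero and let $f:\A^d_k\to\A^n_k$ be an
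embedding.
\begin{itemize}
\item[(1)] Is $f$ rectifiable?
\item[(2)] Is $f$ stably rectifiable?
\end{itemize}
\end{prob}

For a line in the plane, (1) is answered by the theorem of Abhyankar--Moh
\cite{AM} and Suzuki \cite{Sz}. In codimension two even (2) can fail. Indeed
Shastri \cite{Sh} embedded $\A^1_\bR$ in $\A^3_\bR$ as a trefoil knot, and
stabilization does not change the fundamental group of the complement of the
real points. We refer to \cite{WW} and \cite{FD} for recent work on lines in
$\A^3$. In higher codimension one has the following result of Jelonek \cite{Je},
Kaliman \cite{Ka1}, and Nori and Srinivas \cite{Sr}.

\begin{thm}\label{classical}
Let $k$ be algebraically closed. If $c\geq d+2$, every embedding
$\A^d_k\to\A^n_k$ is rectifiable.
\end{thm}

The bound $c\geq d+2$ ensures that a general projection to $\A^{n-1}$ is still
an embedding. We work instead with projections that have double points, and
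obtain a bound which does not depend on $d$. Our main result is:

\begin{thm}\label{main}
Let $k$ be a field of characteristic zero. Every embedding
$f:\A^d_k\to\A^n_k$ of codimension $c\geq4$ is stably rectifiable.
\end{thm}

This settles \ref{problem}(2) in all codimensions $c\geq4$. By Shastri's example
the bound cannot be lowered to $2$. We do not decide the case $c=3$, and we do
not prove that the stabilization can be omitted. The theorem has the following
consequences for $f$ itself.

\begin{cor}\label{cor}
Let $f$ be as in \ref{main}.
\begin{itemize}
\item[(1)] The ideal $I$ of $f(\A^d)$ is generated by $c$ polynomials.
\item[(2)] For some $l\geq 0$ there is an isomorphism
$$
(\A^n-f(\A^d))\times\A^l\simeq(\A^c-\{0\})\times\A^{d+l}.
$$
\end{itemize}
\end{cor}

Since $I/I^2$ is free of rank $c$, statement (1) is a case of Murthy's question
whether an ideal $I$ of a polynomial ring needs no more generators than $I/I^2$.
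The theorem of Mohan Kumar \cite{MK} on that question gives (1) for $c\geq d+2$.
\medbreak

Theorem \ref{main} follows by induction on $d$ from two results. The first one
involves no stabilization. A \emph{shear} of $\A^n_k$ in the direction
$e\in k^n$ is an automorphism $y\mapsto y+H(y)e$, where the polynomial $H$ is
constant on the lines parallel to $e$. An automorphism is \emph{tame} if it is a
product of shears and linear automorphisms.

\begin{thm}\label{level}
Let $f$ be as in \ref{main}, with $d\geq1$. There are tame automorphisms
$\alpha$ of $\A^n_k$ and $\beta$ of $\A^d_k$ such that the first component of
$\alpha f\beta$ is $x_1$.
\end{thm}

Thus $f$ becomes a family of embeddings $\A^{d-1}\to\A^{n-1}$ over the affine
line. The second result deals with such families.

\begin{thm}\label{family}
Let $k$ be a field, $C=k[x]$, and let $f:\A^d_C\to\A^n_C$ be an embedding of
codimension $c\geq3$. Assume that $f\otimes\kappa(\fp)$ is stably rectifiable
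for every prime ideal $\fp$ of $C$. Then $f$ is stably rectifiable.
\end{thm}

We now describe the idea of the proof of \ref{level}. Write $f=(u,v,g)$ with
$g:\A^d\to\A^{n-2}$, and let $p:\A^d\to\A^{d-1}$ be the projection that forgets
$x_1$. It would suffice to find polynomials $H$ and $Q$ with
\begin{equation}\label{sum}
u-x_1=H\circ g+Q\circ p.
\end{equation}
The visible obstruction is a closed chain of points in which consecutive points
lie alternately in one fiber of $g$ and in one fiber of $p$. For $c\geq4$ there
are no such chains in general position. There could still be infinitesimal
obstructions to \eqref{sum}. We bypass them by allowing shears in all directions
of the $(u,v)$-plane, which leave $g$ unchanged. If the resulting problem had no
solution, there would be a minimal closed subscheme on which it has none. In
\S1 we show that such a subscheme carries an infinite chain. The general
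position that is needed is established in \S2.

For \ref{family}, we compare generators of $I$ on the generic fiber with
generators near a special fiber by means of a lemma on Tate algebras. This
exhibits a stabilization of $f$ as a fiber of an affine fibration, to which a
theorem of Asanuma applies (\S3). The proofs are completed in \S4.
\medbreak

Several ideas come from other sources. Theorem \ref{level} is an algebraic
analogue of Hudson's theorem that concordance implies isotopy \cite{Hu}, and the
induction on double loci resembles Zeeman's proof of unknotting in codimension
three \cite{Ze}. Alternating chains are the ``lightning bolts'' of the theory of
sums of two function algebras \cite{MO}. The decomposition into shears in
\ref{claim2} is a form of Anders\'en's lemma \cite{An}; see \cite{EMV} for its
use over rings with nilpotents. Lemma \ref{transv} is a variant of the
transversality theorems of \cite{AFKKZ} and \cite{Ka2}. The use of auxiliary
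variables to clear denominators in \S3 follows \cite{As} and \cite{BEW}.

\section{Fundamental Lemma}

In this section and the next, $k$ is a field of characteristic zero. We fix
affine $k$-schemes $X=\Spec A$ and $Y=\Spec R$ of finite type, a morphism
$p:X\to Y$, and a closed immersion
$$
f=(u,v,g)\;:\;X\to\A^2\times\A^m.
$$
The coordinates on the target are $U$, $V$ and $Z=(Z_1,\dots,Z_m)$. Let
$B=k[g_1,\dots,g_m]\subset A$, let $\fc$ be the largest ideal of $A$ contained
in $B$, and put $D=\Spec A/\fc$. We write $\Omega_g$ for the module of relative
differentials of $g$.

\begin{defn}
Let $L$ be an extension field of $k$. A \emph{zigzag} is a finite or infinite
sequence $P_0,P_1,\dots$ in $X(L)$ such that, whenever the terms are defined,
$$
P_i\neq P_{i+1},\qquad g(P_{2i})=g(P_{2i+1}),\qquad p(P_{2i+1})=p(P_{2i+2}).
$$
\end{defn}

We consider the following conditions.
\begin{enumerate}
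\item[\bf(F)] The morphisms $g$ and $p|_D$ are finite.
\item[\bf(Z)] There is no infinite zigzag over any extension field of $k$.
\item[\bf(T)] For every point $y$ of the scheme $Y$, the map
$$
\fm_y/\fm_y^2\to\bigoplus_{\xi\in D,\ p(\xi)=y}\Omega_g\otimes\kappa(\xi),
\qquad Q\mapsto d(Q\circ p),
$$
is surjective.
\end{enumerate}

Let $G$ be the group generated by the shears of $\A^2\times\A^m$ whose
directions lie in $k^2\times\{0\}$. Its elements fix $Z$. For $\gamma\in G$ we
write $\gamma f=(u_\gamma,v_\gamma,g)$.

\begin{thm}\label{FL}
Assume {\bf(F)}, {\bf(Z)} and {\bf(T)}. For every $h\in A$ there are
$\gamma\in G$ and $Q\in R$ such that $u_\gamma=h+Q\circ p$.
\end{thm}

We need a simple remark on finite algebras.

\begin{lem}\label{cond}
Let $S\to S'$ be a finite ring homomorphism and let $\fp$ be a prime ideal of
$S$. If the image of $S_\fp\to S'_\fp$ contains a nonzero ideal of $S'_\fp$,
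then the image of $S\to S'$ contains a nonzero ideal of $S'$.
\end{lem}

\begin{proof}
Let $\overline S$ be the image of $S$. Choose $a\in S'$ whose image in $S'_\fp$
is a nonzero element of the given ideal. The $S$-module
$(aS'+\overline S)/\overline S$ is finitely generated and vanishes at $\fp$. So
it is killed by some $s\notin\fp$, and $saS'$ is the required ideal.
\end{proof}

We begin the proof of \ref{FL}. Call a closed subscheme $T\subset X$
\emph{solvable} if there are $\gamma\in G$ and $Q\in R$ such that
$$
\epsilon(\gamma,Q):=u_\gamma-h-Q\circ p
$$
vanishes in $\cO(T)$. The empty subscheme is solvable. Suppose that $X$ is not.
Since $X$ is Noetherian, there is a closed subscheme $T\neq\emptyset$ that is
not solvable, but all of whose proper closed subschemes are. Thus:
\begin{enumerate}
\item[$(*)$] For every nonzero ideal $J\subset\cO(T)$ there are $\gamma$ and $Q$
with $\epsilon(\gamma,Q)|_T\in J$.
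\end{enumerate}
Let $\overline B$ and $\overline R$ be the images of $B$ and $R$ in $\cO(T)$.

\begin{claim}\label{claim1}
Neither $\overline B$ nor $\overline R$ contains a nonzero ideal of $\cO(T)$.
Moreover $T\subset D$, and both $g|_T$ and $p|_T$ are finite.
\end{claim}

\begin{proof}
Let $J$ be a nonzero ideal and take $\gamma$ and $Q$ as in $(*)$. If
$J\subset\overline R$, we can make $\epsilon$ vanish on $T$ by changing $Q$. If
$J\subset\overline B$, then $\epsilon(\gamma,Q)=H(g)$ on $T$ for some
$H\in k[Z]$, and we make $\epsilon$ vanish on $T$ by composing $\gamma$ with the
shear $(U,V,Z)\mapsto(U-H(Z),V,Z)$. Both cases contradict the choice of $T$.

In particular the image of $\fc$ in $\cO(T)$ is zero. Hence $T\subset D$, and
the finiteness follows from {\bf(F)}.
\end{proof}

\begin{claim}\label{claim2}
The ring $\overline B$ is reduced.
\end{claim}

\begin{proof}
Otherwise there is $b\in k[Z]$ with $b(g)\neq0$ and $b(g)^2=0$ in $\cO(T)$.
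Apply $(*)$ to the ideal generated by $b(g)$. Since $\gamma f$ is a closed
immersion, there is $H\in k[U,V,Z]$ with
$$
\epsilon(\gamma,Q)=b(g)\,H(u_\gamma,v_\gamma,g)\quad\text{on }T.
$$
In characteristic zero the powers $(V+aU)^j$ with $a=0,\dots,j$ span the binary
forms of degree $j$. So we can write $H=\sum_iH_i(V+a_iU,Z)$ with $a_i\in k$.
Let $\sigma\in G$ be the product, in any order, of the shears
$$
(U,V,Z)\mapsto(U,V,Z)-b(Z)\,H_i(V+a_iU,Z)\cdot(1,-a_i,0).
$$
Each of them fixes $Z$ and is the identity modulo $b$. Therefore the first
component of $\sigma$ is congruent to $U-bH$ modulo $b^2$. It follows that
$\epsilon(\sigma\gamma,Q)$ vanishes on $T$, a contradiction.
\end{proof}

Let $\Theta$ be the set of points of $T$ whose closure has dimension $\dim T$.
Let $q$ be one of the finite morphisms $g|_T$ and $p|_T$, and let $z=q(\eta)$
with $\eta\in\Theta$. A finite morphism preserves the dimensions of closures of
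points. Hence any point of $T$ whose image specializes to $z$ belongs to
$\Theta$ and maps to $z$. This shows
\begin{equation}\label{artin}
q^{-1}(z)\subset\Theta\quad\text{and}\quad
\cO(T)_z=\prod_{\xi\in q^{-1}(z)}\cO_{T,\xi},
\end{equation}
and this ring is Artinian.

\begin{claim}\label{claim3}
The local ring $\cO_{T,\eta}$ is a field for every $\eta\in\Theta$.
\end{claim}

\begin{proof}
Put $y=p(\eta)$ and let $\fn$ be the nilradical of $\cO(T)_y$. Let $\xi\in T$
lie over $y$. As $\xi\in\Theta$, the point $g(\xi)$ is a generic point of
$\Spec\overline B$, and by \ref{claim2} the local ring of $\overline B$ there is
a field. So $\cO_{T,\xi}$ is a quotient of the local ring at $\xi$ of the fiber
of $g$ over $g(\xi)$. The extension $\kappa(\xi)/\kappa(g(\xi))$ is finite and
separable, so $d$ identifies the cotangent space of this fiber at $\xi$ with
$\Omega_g\otimes\kappa(\xi)$. By \eqref{artin} and {\bf(T)}, the map
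$\fm_y\to\fn/\fn^2$ is surjective.

Taking products, we see that $\fm_y^i\to\fn^i/\fn^{i+1}$ is surjective for all
$i\geq1$. Since $\fn$ is nilpotent, it lies in the image of $\cO_{Y,y}$. Now
\ref{cond} and \ref{claim1} give $\fn=0$.
\end{proof}

We can now finish the proof of \ref{FL}. Let $L$ be an algebraic closure of the
residue field of some point of $\Theta$. Let $\Theta(L)$ be the set of
$L$-points of $T$ centered at a point of $\Theta$. It is not empty. Take
$P\in\Theta(L)$ with center $\eta$, let $q$ be $g|_T$ or $p|_T$, and put
$z=q(\eta)$.

Suppose that $P$ is the only $L$-point of $T$ with image $q(P)$. Then $\eta$ is
the only point of $T$ over $z$, and $\kappa(\eta)=\kappa(z)$ because this
extension is finite and separable. By \eqref{artin} and \ref{claim3} we get
$\cO(T)_z=\kappa(z)$, which contradicts \ref{cond} and \ref{claim1}.

Hence there is $P'\neq P$ in $T(L)$ with $q(P')=q(P)$, and $P'\in\Theta(L)$ by
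\eqref{artin}. Applying this alternately to $g$ and $p$, we obtain an infinite
zigzag. This contradicts {\bf(Z)} and proves \ref{FL}. \qed

\section{General position}

Now let $X=\A^d$ and $Y=\A^{d-1}$ with $d\geq1$, and let
$p(x_1,\dots,x_d)=(x_2,\dots,x_d)$. We assume $n\geq d+4$ and put $m=n-2$, so
that
\begin{equation}\label{mbound}
m\geq d+2.
\end{equation}
For any embedding $X\to\A^n$, the letter $g$ denotes its last $m$ components.

\begin{prop}\label{GP}
For every embedding $f:X\to\A^n$ there are a tame automorphism $\alpha$ of
$\A^n$ and $\beta\in\GL_d(k)$ such that $\alpha f\beta$ satisfies {\bf(F)},
{\bf(Z)} and {\bf(T)}.
\end{prop}

For integers $r\geq1$ and $N\geq0$, let $W=W_{r,N}$ be the disjoint union of $r$
copies of $\Spec k[x_1,\dots,x_d]/(x_1,\dots,x_d)^{N+1}$. By translation, an
ordered set of $r$ distinct points of $X$ defines a closed immersion $W\to X$.

\begin{defn}\label{test}
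A \emph{test} consists of a scheme $W=W_{r,N}$, an integer $e\geq1$, a
$k$-scheme $\Lambda$ of finite type with
$$
\dim\Lambda<me,
$$
and the following data, which depend regularly on $\lambda\in\Lambda$:
\begin{itemize}
\item[(i)] $r$ distinct points of $X$, and hence $\iota_\lambda:W\to X$;
\item[(ii)] $e$ linear forms $\ell_{\lambda,1},\dots,\ell_{\lambda,e}$ on
$\cO(W)$, linearly independent for every $\lambda$.
\end{itemize}
An embedding $X\to\A^n$ \emph{passes} the test if the $me$ equations
$\ell_{\lambda,j}(g_i\circ\iota_\lambda)=0$ have no common solution $\lambda$
over any extension field of $k$.
\end{defn}

We shall describe the $\ell_{\lambda,j}$ by their values on a polynomial
$\varphi$ on $X$.

\begin{lem}\label{testZ}
There are finitely many tests such that every embedding which passes them
satisfies {\bf(Z)}.
\end{lem}

\begin{proof}
For $1\leq j\leq d$, let $\Lambda_j$ be the variety of sequences of distinct
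points $P_0,\dots,P_{2j-1}$ with $p(P_{2i+1})=p(P_{2i+2})$ for all $i$, the
indices being read modulo $2j$. Take the $j$ linear forms
$\varphi(P_{2i})-\varphi(P_{2i+1})$. This is a test, because
$\dim\Lambda_j=j(d+1)<jm$.

Let $\Lambda'$ be defined like $\Lambda_d$, with the same linear forms, but
without the condition $p(P_{2d-1})=p(P_0)$. This is a test too, because
$\dim\Lambda'=d(d+2)-1<dm$ by \eqref{mbound}.

For a field $L\supset k$, consider the bipartite graph with vertex set
$\A^m(L)\sqcup Y(L)$ in which each $P\in X(L)$ is an edge joining $g(P)$ to
$p(P)$. A zigzag $P_0,\dots,P_{2d-1}$ is a walk without backtracking in this
graph. If its edges are distinct, the test $\Lambda'$ fails. If they are not,
the walk contains a cycle of some length $2j\leq2d$, and the test $\Lambda_j$
fails. So an embedding which passes these tests has no zigzag with $2d$ terms.
\end{proof}

\begin{lem}\label{testT}
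There are finitely many tests such that every embedding which passes them and
satisfies {\bf(F)} also satisfies {\bf(T)}.
\end{lem}

\begin{proof}
For each $r$ with $1\leq r\leq d$ we define tests of two kinds.

\emph{First kind.} The parameters are distinct points $P_1,\dots,P_r$ in one
fiber of $p$, and nonzero tangent vectors $w_i$ at $P_i$ with
$\sum dp(w_i)=0$. The linear forms are the $r$ derivatives
$d_{P_i}\varphi(w_i)$. The parameter space has dimension
$$
(d-1+r)+rd-(d-1)=r(d+1)<rm.
$$

\emph{Second kind.} The parameters are a point $y_0\in Y$ and, for
$1\leq i\leq r$, polynomials $t_i(s)$, $a_i(s)$ and a vector $w_i(s)$ of $d$
polynomials, all of degree $<d$ in a variable $s$. One entry of each $w_i(s)$ is
required to be $1$; we take one test for each choice of these entries. Put
$$
y(s)=y_0+\int_0^s\sum_ia_i\,dp(w_i),\qquad P_i(s)=(t_i(s),y(s)).
$$
We impose the open conditions that the $t_i(0)$ are distinct and that
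$y'(0)\neq0$. The linear forms are the coefficients of $1,s,\dots,s^{d-1}$ in
\begin{equation}\label{arcforms}
d_{P_i(s)}\varphi\,(w_i(s))\qquad(1\leq i\leq r).
\end{equation}
They depend only on the $d$-jets of $\varphi$ at the points $P_i(0)$.

These $rd$ forms are independent. Indeed, as $y'(0)\neq0$, there are formal
coordinates $\zeta_1,\dots,\zeta_d$ at $P_i(0)$ in which
$P_i(s)=(s,0,\dots,0)$. For arbitrary power series $c_1,\dots,c_d$, the
differential of
$$
\int c_1(\zeta_1)\,d\zeta_1+\sum_{\nu\geq2}c_\nu(\zeta_1)\zeta_\nu
$$
along this arc is $\sum_\nu c_\nu(s)\,d\zeta_\nu$. Since $w_i(0)\neq0$, the
series \eqref{arcforms} can be prescribed modulo $s^d$, and this can be done
independently at the distinct points $P_i(0)$. The parameter space has dimension
at most
$$
d-1+rd\,(d+1)<rd\,(d+2)\leq rd\cdot m,
$$
so we have defined a test.

Consider an embedding which passes all these tests and satisfies {\bf(F)}. The
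tests of the first kind imply:
\begin{enumerate}
\item[$(**)$] If $P_1,\dots,P_r$ are distinct points in one fiber of $p$ and
$0\neq w_i\in\ker d_{P_i}g$, then the vectors $dp(w_i)$ are linearly
independent. In particular $r<d$.
\end{enumerate}
This holds over any field and for any $r$, because a minimal dependent family of
vectors in a space of dimension $d-1$ has at most $d$ members.

Suppose that {\bf(T)} fails at $y\in Y$. Let $L$ be a finite extension of
$\kappa(y)$ which splits the residue fields of the finitely many points of $D$
over $y$, and regard $y$ as a point of $Y(L)=L^{d-1}$. Tensor the map in
{\bf(T)} with $L$ and dualize. We find distinct points $P_1,\dots,P_r\in X(L)$
over $y$, with $r\geq1$, and nonzero vectors $a_iw_i\in\ker d_{P_i}g$, such that
$\sum a_i\,dp(w_i)$ annihilates $\fm_y/\fm_y^2$. Here we choose the scalars
$a_i$ so that one entry of each $w_i$ is $1$. By the exact sequence
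$$
\fm_y/\fm_y^2\to\Omega_{Y/k}\otimes\kappa(y)\to\Omega_{\kappa(y)/k}\to0
$$
and the separability of $L/\kappa(y)$, there is a $k$-derivation $\partial$ of
$L$ with
$$
\partial y=\sum_ia_i\,dp(w_i).
$$
By $(**)$ we have $r<d$ and $\partial y\neq0$. Now apply the $k$-algebra
homomorphism $\exp(s\partial):L\to L[[s]]$ to the coordinates of $y$, $P_i$,
$w_i$ and to the $a_i$. The resulting power series satisfy
$$
y'(s)=\sum_ia_i(s)\,dp(w_i(s)),\qquad y'(0)\neq0,\qquad
d_{P_i(s)}g\,(w_i(s))=0.
$$
Their truncations modulo $s^d$ give an $L$-point at which a test of the second
kind fails. This contradiction proves the lemma.
\end{proof}

For $W=W_{r,N}$, let $M_W$ be the variety of closed immersions $W\to\A^n$. It is
open in the affine space $\cO(W)^n$, and the automorphisms of $\A^n$ act on it.

\begin{lem}\label{transv}
Let finitely many schemes $W=W_{r,N}$ be given. There are an algebraic family
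$(\alpha_a)$ of products of shears of $\A^n$, parametrized by an affine space
$E$ over $k$, and a dense open subset $E^\circ\subset E$ with the following
property. For each given $W$ and each geometric point $\mu$ of $M_W$, the
morphism
$$
E^\circ\to M_W,\qquad a\mapsto\alpha_a\mu,
$$
is smooth.
\end{lem}

\begin{proof}
Fix $W$ and $\mu$. The tangent spaces of $\mu(W)$ have dimension at most $d<n$.
So a general $e\in k^n$ is neither tangent to $\mu(W)$ nor parallel to a line
through two of its points, and the projection along $e$ embeds $\mu(W)$. Then
every function on $\mu(W)$ is the restriction of a polynomial of degree
$\leq\dim_k\cO(W)$ that is constant along $e$. Choose $n$ linearly independent
vectors $e$ of this kind, and compose the corresponding $n$ linear families of
shears. We obtain a family $(\sigma_b)$, parametrized by an affine space, such
that $\sigma_0=\id$ and $b\mapsto\sigma_b\mu$ is smooth at $0$.

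The last condition is open in $\mu$. By composing finitely many such families,
we may assume that it holds for all the given $W$ and all $\mu$. Thus the locus
$\Delta(\mu)$ where $b\mapsto\sigma_b\mu$ is not smooth is always a proper closed
subset.

Choose $\nu$ greater than all the $\dim M_W$, and put
$\alpha_a=\sigma_{b_\nu}\cdots\sigma_{b_1}$ for $a=(b_1,\dots,b_\nu)$. Each
$\sigma_b$ acts as an automorphism of $M_W$. So if $a\mapsto\alpha_a\mu$ is not
smooth at $a$, then
$$
b_i\in\Delta(\sigma_{b_{i-1}}\cdots\sigma_{b_1}\mu)\qquad
\text{for all }1\leq i\leq\nu.
$$
For fixed $\mu$ these $a$ form a set of codimension at least $\nu$. As
$\nu>\dim M_W$, the union of these sets over all $\mu$ is not dense, and we
remove its closure.
\end{proof}

\begin{proof}[Proof of \ref{GP}]
Apply \ref{transv} to the schemes $W$ that occur in the tests of \ref{testZ} and
\ref{testT}. Consider the embeddings
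$$
\delta\,\alpha_af\beta,\qquad
(\delta,a,\beta)\in\Pi:=\GL_n\times E^\circ\times\GL_d.
$$
Take one of the tests, and fix $\delta$, $\beta$ and $\lambda$. The equations in
\ref{test} say that $\alpha_a(f\beta\iota_\lambda)$ lies in a certain linear
subspace of codimension $me$ in $\cO(W)^n$. By \ref{transv}, the $a\in E^\circ$
that satisfy them form a set of codimension at least $me$. Since
$\dim\Lambda<me$, all the tests are passed on a dense open subset of $\Pi$.

Next we check {\bf(F)}, first at the generic point of $\Pi$. As $m>d$, a generic
linear projection of $\alpha_af(X)$ to $\A^m$ is finite and birational onto its
image. So for $\delta\alpha_af$ the morphism $g$ is finite, and $\fc$ contains a
nonzero polynomial $\phi$ with coefficients in $k(\delta,a)$. As $\beta$ is
generic over this field, $\phi\circ\beta$ is monic in $x_1$ up to a nonzero
scalar. Hence {\bf(F)} holds for $\delta\alpha_af\beta$. The integrality of the
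$x_i$ over $B$ and the inclusion $(\phi\circ\beta)A\subset B$ are expressed by
finitely many polynomial identities. These specialize, and so {\bf(F)} holds on
a dense open subset of $\Pi$.

Since $\Pi$ is open in an affine space and $k$ is infinite, the two open subsets
have a common $k$-point. By \ref{testZ} and \ref{testT} it gives the required
$\alpha=\delta\alpha_a$ and $\beta$.
\end{proof}

\section{Embeddings over the affine line}

In this section we prove \ref{family}. For a ring $S$, we write $S^{[l]}$ for a
polynomial ring in $l$ variables over $S$. We use the following known results.

\begin{thm}\label{known}
Let $S$ be a polynomial ring in finitely many variables over a field.
\begin{itemize}
\item[(1)] {\rm(Quillen \cite{Qu}, Suslin \cite{Su1})} Finitely generated
projective $S$-modules are free.
\item[(2)] {\rm(Suslin \cite{Su2})} For $c\geq3$, the group $\SL_c(S)$ is
generated by elementary matrices.
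\item[(3)] {\rm(L\"utkebohmert \cite{Lu})} Finitely generated projective modules
over a Tate algebra $K\langle\xi_1,\dots,\xi_n\rangle$ are free. Here $K$ is a
complete discretely valued field.
\item[(4)] {\rm(Asanuma \cite[Theorem 3.4]{As}, combined with (1))} Let $S'$ be
a finitely generated flat $S$-algebra with
$S'\otimes\kappa(\fp)\simeq\kappa(\fp)^{[r]}$ for all $\fp\in\Spec S$. Then
$S'^{[l]}\simeq S^{[r+l]}$ as $S$-algebras for some $l\geq0$.
\end{itemize}
\end{thm}

We write systems of generators of an ideal as column vectors.

\begin{lem}\label{tate}
Let $\cT=K\langle\xi_1,\dots,\xi_n\rangle$ be as in \ref{known}(3), and let
$J=(\xi_1,\dots,\xi_j)$. Let $c\geq j$, and let $w\in\cT^c$ be a vector whose
entries generate $J$. Then there is $N\in\GL_c(\cT)$ with
$$
Nw=(\xi_1,\dots,\xi_j,0,\dots,0)^t.
$$
\end{lem}

\begin{proof}
We use induction on $j$, for all $n$ and $c$. The case $j=0$ is trivial. Regard
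$\cT'=\cT/(\xi_1)$ and $\cT/J$ as subrings of $\cT$. By the induction hypothesis
for $\cT'$, and after permuting the entries, we may assume
\begin{equation}\label{wbar}
w\equiv(0,\xi_2,\dots,\xi_j,0,\dots,0)^t\pmod{\xi_1}.
\end{equation}
Choose a row vector $a$ with entries in $\cT/J$ such that $aw\equiv\xi_1$ modulo
$J^2$. The $\cT/J$-module $J/J^2$ is free on $\xi_1,\dots,\xi_j$. Comparing the
coefficients of $\xi_1$ shows that $a$ is unimodular. Comparing the other
coefficients shows that $a_2=\dots=a_j=0$. So $aw$ is divisible by $\xi_1$, by
\eqref{wbar}, and the quotient is congruent to $1$ modulo $J$. Hence
$$
aw=\xi_1(1+bw)
$$
for some row vector $b$ over $\cT$.

Put $a'=a-\xi_1b$. Then $a'w=\xi_1$. The ideal generated by the entries of $a'$
therefore contains $\xi_1$, and so it contains the entries of $a$. Thus $a'$ is
unimodular, and by \ref{known}(3) it is the first row of an invertible matrix.

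We may therefore replace $w$ by a vector whose first entry is $\xi_1$.
Subtracting multiples of this entry, we may assume that the other $c-1$ entries
lie in $\cT'$. They generate the ideal $(\xi_2,\dots,\xi_j)$ of $\cT'$, and a
second application of the induction hypothesis finishes the proof.
\end{proof}

\begin{proof}[Proof of \ref{family}]
We may stabilize $f$ as often as we like. After one stabilization the generic
fiber is rectifiable. Then $f$ is rectifiable over $C_s=C[1/s]$ for some nonzero
squarefree $s\in C$, and we may assume that $s$ is not a unit. The ring $C/s$ is
a finite product of fields. After a second stabilization, $f$ is also
rectifiable over $C/s$.

Put $P=C[y_1,\dots,y_n]$. Since $P/I$ is flat over $C$, we have $I_s\cap P=I$,
and $I/sI$ is the ideal of $f$ modulo $s$. We can thus choose:
\begin{itemize}
\item[(i)] a coordinate system $w_1,\dots,w_n$ of $P_s$ over $C_s$ such that
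$w=(w_1,\dots,w_c)^t$ generates $I_s$;
\item[(ii)] elements $\xi_1,\dots,\xi_n\in P$ which form a coordinate system of
$P/s$ over $C/s$, such that $\xi=(\xi_1,\dots,\xi_c)^t$ has entries in $I$ and
generates $I/sI$.
\end{itemize}

\begin{claim}\label{claimM}
There is $M\in\GL_c(P_s)$ such that $Mw$ has entries in $P$ and
$$
Mw\equiv(\varepsilon\xi_1,\xi_2,\dots,\xi_c)^t\pmod s
$$
for some $\varepsilon\in(C/s)^\times$.
\end{claim}

To prove the claim, let $\widehat P$ be the $s$-adic completion of $P$. By (ii),
$\widehat P_s$ is a finite product of Tate algebras in $\xi_1,\dots,\xi_n$. By
Nakayama's lemma, $\xi$ generates $I\widehat P$. Hence $w$ and $\xi$ generate
the same ideal of $\widehat P_s$, and \ref{tate} gives
$N\in\GL_c(\widehat P_s)$ with $Nw=\xi$.

Gluing $P_s^c$ and $\widehat P^c$ along $N$ yields a projective $P$-module of
rank $c$ (see \cite{BL}). It is free by \ref{known}(1). This means that
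$$
N=N_1N_2\quad\text{with }N_1\in\GL_c(\widehat P),\ N_2\in\GL_c(P_s).
$$
By \ref{known}(2), the reduction of $N_1$ modulo $s$ equals
$\diag(\varepsilon^{-1},1,\dots,1)$ times a product of elementary matrices, for
some $\varepsilon\in(C/s)^\times$. Lift this product to $N_3\in\GL_c(P)$ and put
$M=N_3N_2$. Then $Mw=N_3N_1^{-1}\xi$ has entries in $P_s\cap\widehat P=P$, and
it has the stated reduction. This proves the claim.
\medbreak

The entries of $Mw$ need not form a partial coordinate system over $C_s$,
because $M=M(y)$ depends on $y$. We therefore introduce new variables
$z=(z_1,\dots,z_n)$ and put
$$
z^*=y+s^\nu z,\qquad w^*=M(z^*)\,w(y).
$$
For large $\nu$, the entries of $w^*-Mw$ lie in $sP[z]$. So $w^*$ has entries in
$P[z]$, and it has the following two properties.
\begin{itemize}
\item[(a)] Modulo $s$, it is a partial coordinate system which generates
$I[z]/sI[z]$. This follows from \ref{claimM} and (ii).
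\item[(b)] Over $C_s$, it is a partial coordinate system which generates
$I_s[z]$. Indeed $(w_1,\dots,w_n,z^*)$ is a coordinate system of $P_s[z]$, and
$M(z^*)$ is invertible over $C_s[z^*]$.
\end{itemize}
The entries of $w^*$ lie in $I_s[z]\cap P[z]=I[z]$. The finitely generated
module $I[z]/(w^*)$ is killed by a power of $s$ by (b), and multiplication by
$s$ is surjective on it by (a). So it is zero, and $w^*$ generates $I[z]$.

Finally, let $S=C^{[c]}$, and make $P[z]$ an $S$-algebra by sending the
variables to the entries of $w^*$. By (a) and (b), for every prime $\fp$ of $C$
the ring $P[z]\otimes_C\kappa(\fp)$ is a polynomial ring in $2n-c$ variables
over $S\otimes_C\kappa(\fp)$. As $P[z]$ is flat over $C$, the fiberwise
criterion shows that it is flat over $S$. All its fibers over $S$ are polynomial
rings in $2n-c$ variables. By \ref{known}(4), $w^*$ is a partial coordinate
system of $P[z]^{[l]}$ for some $l$. Hence $f\times\id_{\A^{n+l}}$ is
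rectifiable.
\end{proof}

\section{Proof of the Main Theorems}

\begin{proof}[Proof of \ref{level}]
By \ref{GP} we may assume that $f$ satisfies {\bf(F)}, {\bf(Z)} and {\bf(T)}.
Apply \ref{FL} with $h=x_1$. We obtain a tame automorphism $\gamma$ of $\A^n$
such that the first component of $\gamma f$ is $x_1+Q(x_2,\dots,x_d)$. It
remains to compose with the shear $x_1\mapsto x_1-Q(x_2,\dots,x_d)$ of $\A^d$.
\end{proof}

\begin{proof}[Proof of \ref{main}]
We fix $c\geq4$ and use induction on $d$, for all fields of characteristic zero
at once. For $d=0$ a translation rectifies $f$. Let $d\geq1$. Stable
rectifiability is not affected by automorphisms of the source or the target. So
by \ref{level} we may assume that the first component of $f$ is $x_1$. Then $f$
is an embedding
$$
\A^{d-1}_C\to\A^{n-1}_C\qquad\text{over }C=k[x_1].
$$
Its fibers are embeddings of codimension $c$ over fields of characteristic zero,
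and they are stably rectifiable by the induction hypothesis. By \ref{family},
$f$ is stably rectifiable over $C$. A partial coordinate system over $C$ is also
one over $k$, and the theorem follows.
\end{proof}

\begin{proof}[Proof of \ref{cor}]
By \ref{main} there are variables $z_1,\dots,z_l$ such that $I[z]$ is generated
by a partial coordinate system $w_1,\dots,w_c$ of $k[y,z]$. Setting $z=0$ gives
$c$ generators of $I$, which proves (1). A coordinate system containing
$w_1,\dots,w_c$ identifies the complement of $f(\A^d)\times\A^l$ in $\A^{n+l}$
with $(\A^c-\{0\})\times\A^{d+l}$, which proves (2).
\end{proof}

\end{document}
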